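\documentclass[10pt,a4paper]{article}
\usepackage{a4,amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cp}{C_{\rm pos}}
\newcommand{\Co}{C_{\rm or}}
\newcommand{\scp}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Grad}{Grad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lem}{Lemma}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}
\newenvironment{proof}{\noindent{\bf Proof }}{\hfill$\Box$\medskip}

\title{\sc Korn's First Inequality at Positive Temperature\\
and the Melting of Planar Crystals\\ with Dislocations}
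\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Planar harmonic crystals in which dislocations may form without restriction
are shown to have a solid phase. Let $P$ be the elastic distortion of a finite
clamped crystal, distributed according to the Gibbs measure of an energy which
involves only $\sym P$ and the quantized dislocation density $\Curl P$.
If the inverse temperature $\beta$ is large, then
\begin{equation}
\label{main}
\E\scp{T}{P}^2\leq\frac{c}{\beta}\|T\|_{\ell^2}^2
\end{equation}
for every tensor field $T$, with $c$ independent of the size of the crystal.
The Ariza--Ortiz model on the triangular lattice is included.
For skew-symmetric $T$, \eqref{main} expresses long-range orientational order.
The same argument shows that positional correlations decay like a power of the
distance. For Kleinert's model, which contains disclinations as well, we prove
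that a solid, a hexatic and a liquid phase all occur when the angular stiffness
is large. These are the three phases predicted by Kosterlitz, Thouless,
Halperin, Nelson and Young.
\end{abstract}

\section{Introduction: Order in Planar Crystals}

We start from a lattice model for a crystal with dislocations.
Let $\Lambda:=\{-N,\dots,N\}^2$ and let $\B\subset\R^2$ be a lattice, the set of
Burgers vectors. A configuration consists of a displacement $u:\Z^2\to\R^2$,
which vanishes outside $\{-N+1,\dots,N-1\}^2$, and a slip
$\sigma:\Z^2\to\R^{2\times2}$, which has its columns in $\B$ and vanishes outside
$\Lambda$. The elastic distortion and its energy are
\begin{equation}
\label{model}
P=\Grad u-\sigma,\qquad
H=\sum_{x\in\Z^2}W(\sym P(x))+w(\Curl P(x)).
\end{equation}
Derivatives are forward differences, and $W$ is a positive definite quadratic
form on symmetric matrices. The core energy $w:\B\to\R$ is even, with $w(0)=0$
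and $w(q)\geq w_0|q|^2$ for some $w_0>0$. The model of Ariza and Ortiz \cite{AO}
on the triangular lattice has one more slip variable per cell and is written
out in \eqref{tri}.

In the Gibbs measure we integrate $u$ modulo $\B$ and sum over $\sigma$, with
weight $e^{-\beta H}$. Equivalently, the distortions form a closed subgroup of a
finite dimensional space, and $e^{-\beta H}$ is the density with respect to a
Haar measure. Let $\theta:=(P_{21}-P_{12})/2$ be the local rotation angle and let
$\xi\neq0$ be a reciprocal vector, i.e., $\xi\cdot\B\subset2\pi\Z$.
Positional and orientational order are measured by
$$\Cp:=\E\cos\big(\xi\cdot(u(x)-u(y))\big),\qquad
\Co:=\E\cos\big(2\pi(\theta(x)-\theta(y))\big).$$
The theory of Kosterlitz, Thouless, Halperin, Nelson and Young \cite{KT,NH,Y}
predicts three kinds of behavior as $|x-y|\to\infty$:
\begin{center}
\begin{tabular}{l|ll}
 & $\Cp$ & $\Co$\\\hline
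solid & power law & bounded away from zero\\
hexatic & exponential decay & power law\\
liquid & exponential decay & exponential decay
\end{tabular}
\end{center}
The liquid requires disclinations. A lattice model which contains them was
proposed by Kleinert \cite{Kl}, and two successive transitions were observed in
it numerically \cite{JK}.

Without defects the first line of the table is due to Mermin \cite{M}.
Heydenreich, Merkl and Rolles \cite{HMR} proved orientational order for a
nonlinear model with isolated vacancies but no dislocations. Aumann \cite{Au}
allows general defects, at the price of a defect energy which grows with the
size of the system. With a fixed core energy, order at low temperature was
established in three dimensions by Bauerschmidt et al.\ \cite{BCHMR} for a
mesoscopic model and by Giuliani and Theil \cite{GT} for the Ariza--Ortiz model.
These are the results closest to ours. Both use that a dislocation loop pays
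core energy in proportion to its length. In the plane the core energy of a
dipole does not depend on its size, and to our knowledge the existence of the
solid phase has remained open. The variational theory of planar dislocations,
see, e.g., \cite{GLP,Gi,LL}, concerns zero temperature.

The scalar counterpart of the problem is the theorem of Fr\"ohlich and Spencer
\cite{FS} on the Villain model. It cannot be applied by comparison, because $H$
does not control the skew-symmetric part of $P$. For instance, if $\B=\Z^2$, a
grain of side $n$ on which $P$ is a fixed nonzero skew-symmetric integer matrix
has energy of order $n$, whereas $\sum|P|^2$ is of order $n^2$.

We prove that the solid phase exists nevertheless (Theorem \ref{solid}) and that
all three lines of the table occur in Kleinert's model (Theorem \ref{melt}).
The models are geometrically linear, and we make no statement about the
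transition points themselves.

Our argument follows the proof by Neff, Pauly and Witsch \cite{NPW} of
$$c\|P\|\leq\|\sym P\|+\|\Curl P\|$$
for fields with vanishing tangential trace. They take the Helmholtz
decomposition $P=\Grad v+Q$, bound $Q$ by the Maxwell estimate and bound
$\Grad v$ by Korn's first inequality. Of the two constants only Maxwell's grows
with the domain. We therefore keep Korn's inequality and replace the orthogonal
decomposition by a random one. Its remainder $Q$ is lattice valued, joins the
dislocations within small neutral clusters, and satisfies a Maxwell estimate in
the mean with a constant independent of $N$.

The construction of the clusters borrows several ideas. Neutral clusters on a
hierarchy of scales, and test functions flattened near the smaller clusters,
come from \cite{FS}. The counting of islands goes back to G\'acs, see \cite{DRS},
and the auxiliary variables are of Fortuin--Kasteleyn type \cite{ES}. The point
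here is to choose these variables so that all conditional weights are both
nonnegative and positive definite. This replaces the expansion of \cite{FS}.

Section \ref{prelim} collects notation and tools. The decomposition and the
estimate \eqref{main} are proved in section \ref{mainsec}. Disclinations and high
temperatures are treated in section \ref{meltsec}.

\section{Definitions and Preliminaries}
\label{prelim}

Constants $c>0$ may change from line to line. They depend at most on $\B$, $W$
and $w$.

\subsection{Lattice Fields}

Fields are maps on $\Z^2$, and $\scp{\cdot}{\cdot}$ and $\|\cdot\|$ refer to
$\ell^2$. Sites are measured in the maximum norm, and
$\Lambda(x,r):=\{y\in\Z^2:|y-x|\leq r\}$. All other vectors and matrices carry
the Euclidean norm. We set $\nabla_i\chi(x):=\chi(x+e_i)-\chi(x)$, write
$\nabla_i^*$ for the adjoint and $\nabla^2\chi$ for the matrix of second
differences, and define
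$$\grad\chi:=(\nabla_1\chi,\nabla_2\chi),\qquad
\curl v:=\nabla_1v_2-\nabla_2v_1,\qquad
J:=\begin{bmatrix}0&-1\\1&0\end{bmatrix}.$$
The operators $\Grad$ and $\Curl$ act row by row. Then $P=\sym P+\theta J$ with
$\theta=\theta(P)$ as above, and
\begin{equation}
\label{inc}
\begin{aligned}
\Curl(\theta J)&=-\grad\theta,\\
\inc P:=\curl\Curl P
&=\nabla_1^2P_{22}-\nabla_1\nabla_2(P_{12}+P_{21})+\nabla_2^2P_{11}=\inc\sym P.
\end{aligned}
\end{equation}
Summation along paths from a distant site gives the discrete Poincar\'e lemma:
a finitely supported field with vanishing $\curl$ and with components in an
abelian group is the gradient of a finitely supported function with values in
that group.

\begin{lem}
\label{korn}
{\sf(Korn's First Inequality on the Lattice)}
Finitely supported vector fields $v$ satisfy
$\|\Grad v\|\leq\sqrt2\|\sym\Grad v\|$. Hence for every tensor field
$T\in\ell^2$ there is a symmetric field $\tau$ with $\|\tau\|\leq\sqrt2\|T\|$ and
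$\scp{T}{\Grad v}=\scp{\tau}{\Grad v}$ for all such $v$.
\end{lem}

\begin{proof}
For $a,b\in\mathbb{C}^2$ we have
$2|\sym(a\otimes b)|^2=|a|^2|b|^2+|a\cdot\bar b|^2$. Plancherel's theorem gives
the inequality, and Riesz' theorem gives $\tau$.
\end{proof}

\subsection{Measures of Gaussian Type}

Let $\Gamma$ be a closed subgroup of a finite dimensional real vector space,
which we take to be spanned by $\Gamma$. A \emph{linear variable} is a linear map
on this space, and a \emph{form} is a nonnegative quadratic form on it.

Positive definite functions are understood to be continuous. We use the
following standard facts \cite{Ru}. Characters, the functions $e^{-F}$ for forms
$F$, and products of positive definite functions are positive definite. An
integrable positive definite function on $\Gamma$ has a nonnegative Haar
integral. A summable function on a lattice is positive definite if its Fourier
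transform is nonnegative.

A probability measure on $\Gamma$ is \emph{of type} $F$ if it has a Haar density
$e^{-F}g$, where $g$ is nonnegative, integrable and positive definite.
For forms $F,F'$ and a linear subspace $V$ of full measure we have
\begin{equation}
\label{weaken}
\text{type }F\ \text{ and }\ F'\leq F\text{ on }V
\qquad\Longrightarrow\qquad\text{type }F'.
\end{equation}
Indeed, $g$ vanishes outside $V$. With a linear projection $\pi$ onto $V$ the
density is therefore $e^{-F'}g\,e^{-(F-F')\circ\pi}$.

The next bound is classical for Coulomb gases, compare \cite{FS}.

\begin{lem}
\label{gauss}
{\sf(Gaussian Lower Bound)}
Let the measure be of type $F$ and let $f$ be a real linear variable with
$f^2\leq sF$. Then $\E\cos f\geq e^{-s/4}$.
\end{lem}

\begin{proof}
We may assume $s>0$. By \eqref{weaken} the density is $e^{-f^2/s}g$ with $g$ as
above. The function $h(t):=\int_\Gamma g\,e^{itf}$ is nonnegative and even, and
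$e^{-f^2/s}$ is a constant multiple of $\int e^{-st^2/4}e^{itf}dt$. Thus
$$\E e^{if}=\frac{\int e^{-s(t-1)^2/4}h(t)\,dt}{\int e^{-st^2/4}h(t)\,dt}
=e^{-s/4}\,\frac{\int\cosh(st/2)e^{-st^2/4}h(t)\,dt}{\int e^{-st^2/4}h(t)\,dt}
\geq e^{-s/4}.$$
\end{proof}

\begin{lem}
\label{split}
{\sf(Splitting)}
Let $q_i$, $i\in I$, be finitely many linear variables which map $\Gamma$ into a
lattice $\mathcal L$. Let the measure be of type $F+t\sum_i|q_i|^2$ and let
$$p:=\sum_{q\in\mathcal L\setminus\{0\}}e^{-t|q|^2}\leq\frac12.$$
Then, on an enlarged probability space, there is a random set $O\subset I$ of
\emph{open} indices with the following properties. We have $q_i=0$ for
$i\notin O$. Given $O$, the measure is of type $F$. For all $I'\subset I$
$$\Prob(I'\subset O)\leq(2p)^{\#I'}.$$
\end{lem}

\begin{proof}
On $\mathcal L$ put $h(q):=e^{-t|q|^2}$, $h_0:=(1-p)1_{\{0\}}$ and $h_1:=h-h_0$.
These functions are nonnegative, and their Fourier transforms satisfy
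$0\leq\hat h_1\leq2p$ and $\hat h=1-p+\hat h_1$. Hence $h_0$, $h_1$ and $2ph-h_1$
are positive definite. The given density is $e^{-F}g\prod_ih(q_i)$. We define the
joint law with $O$ by the density
$$e^{-F}g\prod_{i\in O}h_1(q_i)\prod_{i\notin O}h_0(q_i).$$
This gives the first two properties. Moreover,
$$\Prob(I'\subset O)=\int_\Gamma e^{-F}g\prod_{i\in I'}h_1(q_i)
\prod_{i\notin I'}h(q_i).$$
Replacing one factor $h_1$ by $2ph$ adds the integral of an integrable positive
definite function. After $\#I'$ replacements the integral equals $(2p)^{\#I'}$.
\end{proof}

Upper bounds will come from the usual spin wave argument. Suppose that a density
on $\Gamma$, or on a quotient of $\Gamma$, is along each line $X+tX_0$ a multiple
of $e^{-bt^2+b'(X)t}$ with a fixed $b>0$. If a character $\Phi$ satisfies
$\Phi(tX_0)=e^{iat}$, then integration along these lines gives
\begin{equation}
\label{wave}
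|\E\Phi|\leq e^{-a^2/(4b)}.
\end{equation}
If the density is constant along the lines and $a\neq0$, then $\E\Phi=0$.

\subsection{Random Crystals}

Suppose that to each point of $\Gamma$ there is attached a field
$P=\Grad u-\sigma$, where $u$ and $\sigma$ are supported in a fixed finite set and
$\sigma$ has its columns in $\B$. We put $S:=\sym P$ and consider two choices of a
defect density $\alpha$:
$$\text{(I)}\quad\alpha:=\Curl P,\qquad\qquad
\text{(II)}\quad\B=\Z^2\text{ and }\alpha:=\inc P.$$
It takes values in $\B$ or in $\Z$, respectively. We speak of a \emph{crystal of
stiffness} $\beta$ if $S$ and $\alpha$ are linear variables and $\Gamma$ carries a
measure of type
$$\beta\big(\|S\|^2+\|\alpha\|^2\big).$$
In case (I) the expression in brackets is the squared norm of \cite{NPW}. By
\eqref{inc}, $S$ and $\alpha$ then determine $P$, and hence $u$ modulo $\B$. Case
(II) is needed for disclinations. Here the diagonal of $S$ determines $u$ modulo
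$\Z^2$, and then $S_{12}=P_{21}-\theta$ determines $\theta$ modulo $1$.

Let $z_C$ be the lexicographically first point of a finite set $C\neq\emptyset$ of
sites. We define the \emph{charge} $q_C$ and an operator $L$ by
\begin{align*}
\text{(I)}&&q_C&:=\sum_{x\in C}\alpha(x)\in\B,
&L\chi&:=(-\nabla_2^*\chi,\nabla_1^*\chi),\\
\text{(II)}&&q_C&:=\sum_{x\in C}\alpha(x)(1,x-z_C)\in\Z^3,&L\chi&:=\chi.
\end{align*}
In both cases \eqref{inc} shows that on the span of $\Gamma$
\begin{equation}
\label{airy}
\scp{\inc^*\chi}{S}=\scp{L\chi}{\alpha}
\end{equation}
for all scalar fields $\chi$. Furthermore,
\begin{equation}
\label{dual}
|q_C|=\max\Big\{\sum_{x\in C}La(x)\cdot\alpha(x)\;:\;
a(x)=a_0+a'\cdot(x-z_C),\ a_0^2+|a'|^2\leq1\Big\}.
\end{equation}

Let us write the Ariza--Ortiz model in this notation. The site $x$ stands for
$x_1a_1+x_2a_2$, where $a_1,a_2$ are unit vectors with $a_1\cdot a_2=1/2$.
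Displacements and slips are described by their scalar products with $a_1,a_2$,
so that $\B$ is generated by $(1,1/2)$ and $(1/2,1)$. The distortions of the three
bonds of the triangle $x,x+e_1,x+e_2$ are $Pe_1$, $Pe_2$ and $P(e_1-e_2)-\eta$.
Here $\eta:\Lambda\to\B$ accounts for the slip on the third bond and is summed
over. The two triangles of a cell have Burgers vectors $\eta$ and $\Curl P-\eta$.
The squared elongations of the bonds and the core energies add up to
\begin{equation}
\label{tri}
H=\sum_x\tfrac12\big(P_{11}^2+P_{22}^2
+(P_{11}+P_{22}-P_{12}-P_{21}-\eta_1+\eta_2)^2\big)+w(\eta)+w(\Curl P-\eta).
\end{equation}

\begin{lem}
\label{examples}
For $\beta\geq c$ the Gibbs measures of \eqref{model} and \eqref{tri} are crystals
of stiffness $\beta/c$ in the sense of {\rm(I)}.
\end{lem}

\begin{proof}
Write $e^{-\beta w(q)}=e^{-\beta w_0|q|^2/2}h(q)$. Then $h$ is even, $h(0)=1$, and
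$\sum_{q\neq0}h(q)\leq1$ for large $\beta$. So $h$ is positive definite on $\B$.
Let $H'$ be $H$ with $w$ replaced by $w_0|\cdot|^2/2$. This form dominates
$(\|S\|^2+\|\alpha\|^2+\|\eta\|^2)/c$, where $\eta:=0$ for \eqref{model}. By
\eqref{inc} it vanishes only at the origin, so $e^{-\beta H'/2}$ is integrable.
Hence the measure is of type $\beta H'/2$, and \eqref{weaken} applies.
\end{proof}

\section{Main Results}
\label{mainsec}

We use the scales
$$\ell_{k+1}:=\ell_k^{3/2},\qquad R_k:=\ell_k^{5/4},\qquad k\geq0,$$
where $\ell_0$ is a sufficiently large absolute constant. In particular,
$$\ell_k^{1/8}\geq100,\qquad\sum_{j<k}5R_j\leq\ell_k.$$
Consider finite sets $A_0\supset A_1\supset\dots$ of sites. A \emph{$k$-island} is
a nonempty set $C\subset A_k$ with
$$\diam C\leq2\ell_k,\qquad\dist(C,A_k\setminus C)>\ell_{k+1}/4.$$
Two different $k$-islands are disjoint and thus more than $\ell_{k+1}/4$ apart.
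We always assume that $A_j\setminus A_{j+1}$ is a union of $j$-islands, which we
call \emph{removed}. To a $k$-island $C$ we assign the perforated box
$$U_{C,k}:=\Lambda(z_C,2R_k)\setminus\bigcup_{j<k}\ \bigcup_{D\ j\text{-island}}
\Lambda(z_D,2R_j).$$
For different pairs $(C,k)$ these sets are disjoint.

\begin{lem}
\label{island}
{\sf(Energy of an Island)}
Let $A_0,\dots,A_k$ be given. Let $V_k$ be the linear subspace on which
$\alpha=0$ outside $A_0$ and $q_D=0$ for all removed $j$-islands $D$, $j<k$.
There is an absolute constant $c_1$ such that on $V_k$ every $k$-island $C$
satisfies
$$|q_C|^2\log\ell_k\leq c_1\sum_{x\in U_{C,k}}|S(x)|^2.$$
\end{lem}

\begin{proof}
All constants in this proof are absolute. We construct a test function for
\eqref{airy} and measure it in the seminorms
$$[\chi]_j^2:=\sum_x\max_{\Lambda(x,\ell_j)}|\nabla^2\chi|^2,$$
which increase with $j$. Let $a$ attain the maximum in \eqref{dual}. Fix a smooth
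function $\zeta$ with $\zeta=1$ on $(-\infty,9/8]$ and $\zeta=0$ on $[5/4,\infty)$.
With the Euclidean norm $|\cdot|_2$ put
$$\chi_k(x):=a(x)\,\zeta\Big(\frac{\log|x-z_C|_2}{\log\ell_k}\Big).$$
Then $\chi_k=a$ on $\Lambda(z_C,4\ell_k)$ and $\chi_k=0$ outside $\Lambda(z_C,R_k)$.
The second differences are bounded by $c/(|x-z_C|\log\ell_k)$ and vanish unless
$3\ell_k\leq|x-z_C|\leq2R_k$. Hence
$$[\chi_k]_k^2\leq c/\log\ell_k.$$

For $j=k-1,\dots,0$ we make the function affine near all $j$-islands $D$ by
setting
$$\chi_j:=\chi_{j+1}-\sum_D\varphi_D(\chi_{j+1}-a_D).$$
Here $a_D$ is the affine function which agrees with $\chi_{j+1}$ at $z_D$,
$z_D+e_1$ and $z_D+e_2$. The cutoff $\varphi_D$ has values in $[0,1]$, equals $1$
on $\Lambda(z_D,3R_j)$ and vanishes outside $\Lambda(z_D,4R_j)$. Its differences of
order $i=1,2$ are bounded by $cR_j^{-i}$.

Let $M_D$ be the maximum of $|\nabla^2\chi_{j+1}|$ on $\Lambda(z_D,6R_j)$. On
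$\Lambda(z_D,5R_j)$ the differences of $\chi_{j+1}-a_D$ of order $i=0,1,2$ are
bounded by $cR_j^{2-i}M_D$. So the second differences of
$\varphi_D(\chi_{j+1}-a_D)$ are bounded by $cM_D$ and vanish outside this box.
The boxes $\Lambda(z_D,\ell_{j+1}/8)$ are disjoint, and for each of their points
$x$ we have $\Lambda(x,\ell_{j+1})\supset\Lambda(z_D,6R_j)$. Therefore
$$[\chi_j-\chi_{j+1}]_j^2\leq cR_j^2\sum_DM_D^2
\leq c\,\frac{R_j^2}{\ell_{j+1}^2}\,[\chi_{j+1}]_{j+1}^2,$$
and so $[\chi_j]_j\leq(1+c\ell_j^{-1/4})[\chi_{j+1}]_{j+1}$. The product of these
factors is bounded. Thus $\chi:=\chi_0$ satisfies
\begin{equation}
\label{cap}
\|\inc^*\chi\|^2\leq c[\chi]_0^2\leq c_1/\log\ell_k.
\end{equation}

Suppose that $\chi_{j+1}$ equals an affine function on a box $\Lambda(y,r)$. If
$\varphi_D(x)\neq0$ for some $x\in\Lambda(y,r-5R_j)$, then $a_D$ is that affine
function. So $\chi_j=\chi_{j+1}$ on $\Lambda(y,r-5R_j)$. By iteration, if $\chi_j$
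is affine on $\Lambda(y,r)$, then $\chi=\chi_j$ on $\Lambda(y,r-\ell_j)$. It
follows that
\begin{itemize}
\item $\chi=a$ on $\Lambda(z_C,3\ell_k)$,
\item $\chi=0$ outside $\Lambda(z_C,R_k+\ell_k)$, and in particular near
$A_k\setminus C$,
\item $\chi$ is affine on $\Lambda(z_D,2R_j+2)$ for every $j$-island $D$ with $j<k$.
\end{itemize}
By the last two properties $\inc^*\chi$ vanishes outside $U_{C,k}$. The set $A_0$
is the disjoint union of $C$, $A_k\setminus C$ and the removed islands. By
\eqref{dual} the latter do not contribute to $\scp{L\chi}{\alpha}$. Hence
$|q_C|=\scp{L\chi}{\alpha}=\scp{\inc^*\chi}{S}$, and \eqref{cap} gives the claim.
\end{proof}

\begin{lem}
\label{helm}
{\sf(Random Helmholtz Decomposition and Maxwell Estimate)}
There is $\beta_0$, depending only on $\B$, such that for every crystal of
stiffness $\beta\geq\beta_0$ the following holds. On an enlarged probability space
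there are a random variable $\omega$ with countably many values and a linear
operator $G$ determined by $\omega$, such that:
\begin{itemize}
\item[\rm(i)] Given $\omega$, the measure is of type
$\frac\beta2(\|S\|^2+\|\alpha\|^2)$.
\item[\rm(ii)] Almost surely there is a finitely supported $v$ with $v\equiv u$
modulo $\B$ and
$$P=\Grad v+Q,\qquad Q:=G\alpha.$$
In case {\rm(II)} this holds after adding to $P$ a field $nJ$ with integer valued
$n$.
\item[\rm(iii)] $\E\|G^*T\|^2\leq\|T\|^2$ for every deterministic tensor field
$T\in\ell^2$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: The sets $A_k$.}
We arrange that, given $A_0,\dots,A_k$, the measure is concentrated on $V_k$ and
is of type
$$F_k:=\frac\beta2\big(\|S\|^2+\|\alpha\|^2\big)
+\frac\beta2\sum_{x\notin U^k}|S(x)|^2,\qquad
U^k:=\bigcup_{j<k}\ \bigcup_{D\ j\text{-island}}U_{D,j}.$$
For $k=0$ we apply Lemma \ref{split} with $t=\beta/2$ to the finitely many
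nontrivial variables $\alpha(x)$, and we let $A_0$ be the set of open sites.

Now condition on $A_0,\dots,A_k$. The perforated boxes are disjoint, so Lemma
\ref{island} gives
$$F_k\geq F_{k+1}+t_k\sum_{C\ k\text{-island}}|q_C|^2\quad\text{on }V_k,\qquad
t_k:=\frac{\beta\log\ell_k}{2c_1}.$$
By \eqref{weaken} we may apply Lemma \ref{split} to the charges of the
$k$-islands. We obtain $A_{k+1}$ from $A_k$ by removing the islands which are not
open. They have charge zero, so the required properties hold for $k+1$.

For large $t$ the number $p$ of Lemma \ref{split} is at most $e^{-t/c}$. We fix
$\beta_0$ so large that $2p\leq\ell_0^{-8}$ in the first application and
$2p\leq\ell_k^{-8}$ in the application to $k$-islands, for all $k$.

\emph{Step 2: The sets $A_k$ are sparse.}
We claim that
\begin{equation}
\label{sparse}
\Prob(Y\subset A_k)\leq\ell_k^{-8\#Y}
\end{equation}
for every finite set $Y$ whose points are more than $\ell_k$ apart. For $k=0$ this
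follows from Lemma \ref{split}.

Assume \eqref{sparse} for $k$, and let the points of $Y$ be more than $\ell_{k+1}$
apart. Call $y\in A_k$ a partner of $x$ if $\ell_k<|y-x|\leq\ell_{k+1}/3$. If
$x\in A_{k+1}$ has no partner, then $A_k\cap\Lambda(x,\ell_k)$ is a $k$-island, and
it is open. So if $Y\subset A_{k+1}$, we can split $Y$ into a set $Y_1$ of points
lying in different open $k$-islands and a set $Y_2$ of points with partners.

Fix such a splitting and one partner for each point of $Y_2$. There are at most
$\ell_{k+1}^2=\ell_k^3$ choices for each partner. The points of $Y$ and the chosen
partners are all more than $\ell_k$ apart, so \eqref{sparse} applies to them. Given
$A_0,\dots,A_k$, the islands containing $Y_1$ are all open with probability at most
$\ell_k^{-8\#Y_1}$. Summing over the choices we get
$$\Prob(Y\subset A_{k+1})\leq\big(\ell_k^{-16}+\ell_k^{3}\ell_k^{-16}\big)^{\#Y}
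\leq\ell_k^{-12\#Y}=\ell_{k+1}^{-8\#Y}.$$
This proves \eqref{sparse}.

Since $A_0$ lies in a fixed finite set, almost surely some $A_k$ is empty. Let
$\omega$ be the sequence $A_0,A_1,\dots$ up to its first empty member. Then (i)
follows from Step 1 and \eqref{weaken}. The removed islands form a partition of
$A_0$, and each of them has charge zero.

\emph{Step 3: The operator $G$.}
Let $C$ be a removed $k$-island, $z:=z_C$ and $x\in C$. Summing
$\nabla_i\delta_y=\delta_{y-e_i}-\delta_y$ along a shortest lattice path we find
\begin{equation}
\label{path}
\delta_x-\delta_z=\nabla_1\gamma_x^1+\nabla_2\gamma_x^2.
\end{equation}
The functions $\gamma_x^i$ are integer valued, are supported in the smallest
rectangle containing $C$, and have total $\ell^1$-norm at most $4\ell_k$. In case
(I) we put $G_x\alpha(x):=\alpha(x)\otimes(-\gamma_x^2,\gamma_x^1)$. This tensor
field has $\Curl$ equal to $\alpha(x)(\delta_x-\delta_z)$.

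In case (II) we pair \eqref{path} with the coordinate functions and find
$\sum_y\gamma_x^i(y)=-(x-z)_i$. We then apply \eqref{path} again, to each point
mass of $\gamma_x^i$. By \eqref{inc} the result has the form
$$\delta_x-\delta_z+\sum_i(x-z)_i\nabla_i\delta_z=\inc G_x.$$
Here $G_x$ is an integer valued tensor field, supported in the same rectangle,
with $\ell^1$-norm at most $16\ell_k^2$.

In both cases we set $Q=G\alpha:=\sum_{x\in A_0}G_x\alpha(x)$. For
$x\in A_k\setminus A_{k+1}$ we have
$|G^*T(x)|\leq16\ell_k^2\max_{\Lambda(x,2\ell_k)}|T|$. Hence \eqref{sparse} gives,
with an absolute constant $c$,
$$\E\|G^*T\|^2\leq c\sum_k\ell_k^{-8}\,\ell_k^4\,\ell_k^2\,\|T\|^2\leq\|T\|^2,$$
because $\ell_0$ is large. This is (iii).

It remains to prove (ii). The columns of $Q$ lie in $\B$, and all removed islands
have charge zero. In case (I) we therefore have $\Curl Q=\alpha=-\Curl\sigma$. So
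$\sigma+Q=\Grad b$ with a finitely supported $\B$-valued $b$. In case (II) we have
$\curl\Curl(\sigma+Q)=0$. So $\Curl(\sigma+Q)=-\grad n=\Curl(nJ)$ with a finitely
supported integer valued $n$, and then $\sigma+Q-nJ=\Grad b$ with $b$ as before.
In both cases $v:=u-b$ satisfies (ii).
\end{proof}

The argument of \cite{NPW} now applies. In case (II), $P$ denotes the field from
Lemma \ref{helm} (ii). This choice affects neither $S$ nor $\theta$ modulo $1$.

\begin{theo}
\label{maintheo}
{\sf(Korn's First Inequality in the Mean)}
For every crystal of stiffness $\beta\geq\beta_0$ and every tensor field
$T\in\ell^2$
\begin{equation}
\label{mean}
\E\cos\scp{T}{P}\geq e^{-4\|T\|^2/\beta},\qquad
\E\scp{T}{P}^2\leq\frac8\beta\|T\|^2.
\end{equation}
Moreover, for $r:=|x-y|\geq2$
\begin{equation}
\label{order}
\Co\geq e^{-16\pi^2/\beta},\qquad\Cp\geq r^{-c|\xi|^2/\beta}.
\end{equation}
\end{theo}

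\begin{proof}
Let $\tau$ be the symmetric field which Lemma \ref{korn} assigns to $T$. By Lemma
\ref{helm} (ii)
$$\scp{T}{\Grad v}=\scp{\tau}{S}-\scp{G^*\tau}{\alpha},\qquad
\scp{T}{P}=\scp{\tau}{S}+\scp{G^*(T-\tau)}{\alpha}.$$
For fixed $\omega$ the right hand sides are linear variables. By Lemma \ref{helm}
(i) we may apply Lemma \ref{gauss} to the second one with
$$s=\frac2\beta\big(\|\tau\|^2+\|G^*(T-\tau)\|^2\big).$$
Lemma \ref{helm} (iii) gives
$\E s\leq\frac2\beta\big(2+(1+\sqrt2)^2\big)\|T\|^2\leq16\|T\|^2/\beta$. So the
first estimate in \eqref{mean} follows from Jensen's inequality. Replacing $T$ by
$tT$ and letting $t\to0$ gives the second, by Fatou's lemma. The choice
$T=\pi J(\delta_x-\delta_y)$ gives the bound for $\Co$.

In the same way $\E\cos\scp{T}{\Grad v}\geq e^{-4\|T\|^2/\beta}$. Let $j$ be the
unit electrical current between $y$ and $x$ in $\Z^2$, so that
$\scp{j}{\grad\chi}=\chi(x)-\chi(y)$ for finitely supported $\chi$. Its energy
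$\|j\|^2$ is the effective resistance, which is at most $c\log r$. For
$T=\xi\otimes j$ we have $\scp{T}{\Grad v}\equiv\xi\cdot(u(x)-u(y))$ modulo $2\pi$.
This gives the bound for $\Cp$.
\end{proof}

From now on $r:=|x-y|\geq2$ and $\Lambda(x,r)\subset\Lambda$. All estimates are
uniform in $N$ and hence pass to any limit $N\to\infty$.

\begin{theo}
\label{solid}
{\sf(Solid Phase)}
For the model \eqref{model} and for the Ariza--Ortiz model \eqref{tri} there is $c$
such that for all $\beta\geq c$ the estimate \eqref{main} holds, and
$$\E|P(x)|^2\leq c/\beta,\qquad\Co\geq e^{-c/\beta},\qquad
r^{-c|\xi|^2/\beta}\leq\Cp\leq r^{-|\xi|^2/(c\beta)}.$$
\end{theo}

\begin{proof}
Lemma \ref{examples} and Theorem \ref{maintheo} give everything except the last
upper bound. For this we replace $u$ by $u+t\chi\xi$ with
$\chi(z):=\max\{0,\log(r/(1+|z-x|))\}$. The core energy does not change, and
\eqref{wave} applies with $a=|\xi|^2\log r$ and $b\leq c\beta|\xi|^2\log r$.
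\end{proof}

\begin{rem}
{\sf(Bond Directions)}
Orientational order can also be read off from the displacement alone. The choice
$T=\xi\otimes e_i\,(\delta_x-\delta_y)$ in \eqref{mean} gives
$$\E\cos\big(\xi\cdot(u(x+e_i)-u(x)-u(y+e_i)+u(y))\big)\geq e^{-c|\xi|^2/\beta}.$$
\end{rem}

\section{Disclinations: a Model of Kleinert}
\label{meltsec}

Let $\B=\Z^2$ and let $P=\Grad u-\sigma$ be as in \eqref{model}. In addition, let
$m$ be an integer valued vector field with $m_i(z)=0$ unless $z$ or $z+e_i$ lies in
$\Lambda$. Up to normalization and the placement of the difference operators, the
energy of \cite{Kl,JK} is
\begin{equation}
\label{kleinert}
H=\sum_zW(S(z))+\kappa|K(z)|^2,\qquad S=\sym P,\qquad K:=\grad\theta-m.
\end{equation}
Here $\kappa>0$ is the angular stiffness and $\curl m$ is the density of
disclinations. The pairs $(S,K)$ form a closed group $\Gamma$, and the Gibbs measure
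has a Haar density proportional to $e^{-\beta H}$. Constants do not depend on
$\kappa$.

We begin with high temperatures. The proof combines spin waves with subcritical
percolation, as in \cite{ISV}.

\begin{lem}
\label{hot}
{\sf(High Temperature)}
There is $\beta_1>0$, depending only on $W$, such that for $\beta\leq\beta_1$ and
$t=2\pi$
\begin{equation}
\label{hotest}
|\Cp|\leq ce^{-r},\qquad
\big|\E e^{it(\theta(x)-\theta(y))}\big|
\leq c\Big(\frac{1+e^{-t^2/(c\beta\kappa)}}2\Big)^{\log_8r}.
\end{equation}
If also $\beta\kappa\leq\beta_1$, then $|\Co|\leq ce^{-r}$. The estimates
\eqref{hotest} hold as well for the model in which $m=0$ is imposed, and then for
all $t\in\R$.
\end{lem}

\begin{proof}
\emph{Step 1: Percolation.}
Symmetric integer slips change neither $K$ nor the observables. We pass to the
quotient of $\Gamma$ by these slips, where the density is proportional to
$$e^{-\beta\kappa\|K\|^2}\prod_{z\in\Lambda}V(S(z)),\qquad
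V(M):=\sum_{M'\in\Z^{2\times2}_{\sym}}e^{-\beta W(M-M')}.$$
By Poisson's formula $\min V/\max V\geq1-\varepsilon$ for any given
$\varepsilon>0$, if $\beta_1$ is small. Given the configuration, declare the sites
$z\in\Lambda$ open independently with probabilities
$1-\min V/V(S(z))\leq\varepsilon$. The set $O$ of open sites can be coupled so that
it is contained in a Bernoulli set $O'\subset\Z^2$ of density $\varepsilon$. Given
$O$, the density is proportional to
$$e^{-\beta\kappa\|K\|^2}\prod_{z\in O}\big(V(S(z))-\min V\big).$$
Call a vector field $v$ \emph{admissible} if it is supported in $\Lambda(x,r-2)$ and
$\sym\Grad v=0$ on $O$. Adding a multiple of such a field to $u$ affects only the
first factor.

Two sites are called adjacent if their distance is at most $4$. Let $\rho(z)$ be the
diameter of the cluster of $z$ in $O\cup\{z\}$. For $\varepsilon$ small, counting
paths gives $\Prob(\rho(z)\geq s)\leq e^{-s}$, for $O$ as well as for $O'$. For a
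cluster $Z$ let $\varphi_Z$ be the indicator function of $\{z:\dist(z,Z)\leq2\}$.

\emph{Step 2: Exponential decay.}
Let $Z$ be the cluster of $x$ in $O\cup\{x\}$ and suppose $\rho(x)\leq r-5$. Put
$\psi(z):=\xi\cdot z$ and $v:=\grad(\varphi_Z\psi)$. Then $\Grad v$ is symmetric and
vanishes on $O$. So $v$ is admissible and does not change $K$. Since $v(x)=\xi$ and
$v(y)=0$, the conditional expectation of $e^{i\xi\cdot(u(x)-u(y))}$ vanishes. This
proves the first estimate in \eqref{hotest}.

If $\beta\kappa$ is small too, we also sum over $m$. The density becomes a product
of nearly constant functions of $(S(z),K(z))$, and we define $O$ by means of these.
The field $v(z):=\varphi_Z(z)Jz$ changes neither $S$ nor $K$ on $O$. For
$\rho(x)\leq r-5$ it changes $\theta(x)-\theta(y)$ by $1$. As before we get
$|\Co|\leq ce^{-r}$.

\emph{Step 3: Power law decay.}
We return to the set $O$ of Step 1. Call a scale $s=8^i$ with $s_0\leq s\leq r/8$
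\emph{good} if
$$\sum_{s\leq|z-x|\leq2s}(1+\rho(z))^6\leq c_2s^2.$$
By Markov's inequality we can fix $c_2$ so that each scale is good for $O'$ with
probability at least $1/2$. We then fix $s_0\geq100$ so that goodness implies
$\rho(z)\leq s/8$ for all $z$ in the sum. Goodness is then decided within the
annulus $s/2<|z-x|<4s$, and these annuli are disjoint. So the scales are good for
$O'$ independently. A scale which is good for $O'$ is good for $O$.

Let $s$ be good for $O$. Choose $v_0$ with $v_0(z)=J(z-x)$ for $|z-x|\leq s$, with
$v_0(z)=0$ for $|z-x|\geq2s$, and with $|\nabla^2v_0|\leq c/s$. Consider the
clusters $Z$ of $O$ which meet $\{s\leq|z-x|\leq2s\}$. Let $a_Z$ be the affine map
which agrees with $v_0$ at $z_Z$, $z_Z+e_1$ and $z_Z+e_2$, and let
$\psi_Z(z):=\frac12z\cdot(\sym\Grad a_Z)z$. We put
$$v_s:=v_0-\sum_Z\big(\varphi_Z(v_0-a_Z)+\grad(\varphi_Z\psi_Z)\big).$$
On such a cluster $Z$ the field $\Grad v_s=\Grad a_Z-\sym\Grad a_Z$ is
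skew-symmetric. At all other open sites $\Grad v_s=\Grad v_0\in\{0,J\}$. So $v_s$ is
admissible.

The terms $\grad(\varphi_Z\psi_Z)$ do not contribute to
$\theta_s:=\theta(\Grad v_s)$. The fields $\varphi_Z(v_0-a_Z)$ have disjoint supports
and squared norms at most $c(1+\diam Z)^6/s^2$. Since $s$ is good,
$\|\grad\theta_s\|^2\leq c$. Moreover $\theta_s(x)=1$, $\theta_s(y)=0$, and
$\grad\theta_s$ is supported in $s/2<|z-x|<4s$.

Let $\nu$ be the number of good scales. We apply \eqref{wave} to the sum of the
corresponding fields $v_s$, with $a=t\nu$ and $b\leq c\beta\kappa\nu$. Given $O$, the
expectation of $e^{it(\theta(x)-\theta(y))}$ is thus at most
$e^{-\nu t^2/(c\beta\kappa)}$ in modulus. Finally, $\nu$ dominates a binomial
variable with success probability $1/2$ and at least $\log_8r-c$ trials. Averaging
over $O$ gives the second estimate in \eqref{hotest}. The sum over $m$ was not used
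for \eqref{hotest}, which proves the last assertion.
\end{proof}

\begin{theo}
\label{melt}
{\sf(Melting in Two Stages)}
There are $0<\beta_1<\beta_2$ and $c$, depending only on $W$, such that for all
$\kappa\geq1$ the model \eqref{kleinert} satisfies:
\begin{itemize}
\item[\rm(i)] {\sf(Solid)} If $\beta\geq\beta_2$, then
$$r^{-c|\xi|^2/\beta}\leq\Cp\leq r^{-|\xi|^2/(c\beta\kappa)},\qquad
\Co\geq e^{-c/\beta}.$$
\item[\rm(ii)] {\sf(Hexatic)} If $\beta_2/\kappa\leq\beta\leq\beta_1$, then
$$|\Cp|\leq ce^{-r},\qquad
r^{-c/(\beta\kappa)}\leq\Co\leq cr^{-1/(c\beta\kappa)}.$$
\item[\rm(iii)] {\sf(Liquid)} If $\beta\leq\beta_1/\kappa$, then
$|\Cp|+|\Co|\leq ce^{-r}$.
\end{itemize}
In particular, for $\kappa>\beta_2/\beta_1$ there are at least two phase transitions.
\end{theo}

\begin{proof}
Since $H$ is a positive definite quadratic form, the measure is of type $\beta H/2$.
The operator $\inc$ is bounded, so we have a crystal of stiffness $\beta/c$ in the
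sense of (II). The lower bounds in (i) follow from \eqref{order}. The upper bound
follows as in Theorem \ref{solid}, now with $b\leq c\beta\kappa|\xi|^2\log r$. Lemma
\ref{hot} gives (iii) and the upper bounds in (ii).

For the lower bound in (ii) let $P'$ be the tensor field with first row $K$ and second
row zero. It is the distortion of the displacement $u':=(\theta,0)$ with an integer
slip, and $\|\sym P'\|^2+\|\Curl P'\|^2\leq9\|K\|^2$. So $P'$ is a crystal of
stiffness $\beta\kappa/18$ in the sense of (I). Its positional correlation for the
reciprocal vector $(2\pi,0)$ is $\Co$, and \eqref{order} applies again.
\end{proof}

Finally, the models without disclinations melt too, and they become hexatic. The
condition on $\B$ below holds for \eqref{tri} with $\lambda=3/2$.

\begin{cor}
Let $w(q)=w_0|q|^2$ and $\lambda\Z^2\subset\B$ for some $\lambda>0$. Then for
$\beta\leq1/c$ the models \eqref{model} and \eqref{tri} satisfy
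$$0\leq\Cp\leq ce^{-r},\qquad r^{-c/\beta}\leq\Co\leq cr^{-1/c}.$$
\end{cor}

\begin{proof}
Now $F:=\beta H$ is a positive definite form, and the measure is of type $F/2$. Both
correlations are of the form $\E\cos f$ with a linear variable $f$; for $\Cp$ one
sums $\xi\cdot Pe_i$ with signs along a path. So they are positive by Lemma
\ref{gauss}. With the current $j$ from the proof of Theorem \ref{maintheo} we have
$\theta(x)-\theta(y)=\scp{j}{\Curl S-\Curl P}$. Hence Lemma \ref{gauss} also gives
the lower bound for $\Co$.

Let $\Gamma'\subset\Gamma$ be the subgroup with $\eta=0$ and slips in $\lambda\Z^2$.
By \eqref{inc}, on its span
$$F\leq F':=c\beta\big(\|S\|^2+\|\grad\theta\|^2\big).$$
After division by $\lambda$, the measure with weight $e^{-F'}$ on $\Gamma'$ is the
model with $m=0$ from Lemma \ref{hot}. It therefore obeys the asserted upper bounds.
It remains to show that passing from $(\Gamma,F)$ to $(\Gamma',F')$ does not decrease
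$\E\cos f$. This is a correlation inequality of Ginibre type \cite{Gin,RS}, and we
recall its proof.

Let $X\in\Gamma$ and $X'\in\Gamma'$ be independent with these two laws, and put
$X_\pm:=X\pm X'$. The pair $(X_+,X_-)$ ranges over all pairs in $\Gamma$ which lie in
a common coset of $2\Gamma'$. Its density is proportional to
$$e^{-F(X_+)/2}\,e^{-F(X_-)/2}\,e^{-(F'-F)((X_+-X_-)/2)},$$
which is a positive definite kernel on each coset. Since
$$\cos f(X')-\cos f(X)=2\sin\big(f(X_+)/2\big)\sin\big(f(X_-)/2\big),$$
integration over each coset shows that the left hand side has nonnegative expectation.
\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AO} M.~P. Ariza and M.~Ortiz.
Discrete crystal elasticity and discrete dislocations in crystals.
{\em Arch. Ration. Mech. Anal.}, 178:149--226, 2005.

\bibitem{Au} S.~Aumann.
Spontaneous breaking of rotational symmetry with arbitrary defects and a rigidity
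estimate. {\em J. Stat. Phys.}, 160:168--208, 2015.

\bibitem{BCHMR} R.~Bauerschmidt, D.~Conache, M.~Heydenreich, F.~Merkl, and
S.~W.~W. Rolles. Dislocation lines in three-dimensional solids at low temperature.
{\em Ann. Henri Poincar\'e}, 20:3019--3057, 2019.

\bibitem{DRS} B.~Durand, A.~Romashchenko, and A.~Shen.
Fixed-point tile sets and their applications.
{\em J. Comput. System Sci.}, 78:731--764, 2012.

\bibitem{ES} R.~G. Edwards and A.~D. Sokal.
Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte
Carlo algorithm. {\em Phys. Rev. D}, 38:2009--2012, 1988.

\bibitem{FS} J.~Fr\"ohlich and T.~Spencer.
The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the
Coulomb gas. {\em Comm. Math. Phys.}, 81:527--602, 1981.

\bibitem{GLP} A.~Garroni, G.~Leoni, and M.~Ponsiglione.
Gradient theory for plasticity via homogenization of discrete dislocations.
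{\em J. Eur. Math. Soc.}, 12:1231--1266, 2010.

\bibitem{Gin} J.~Ginibre. General formulation of Griffiths' inequalities.
{\em Comm. Math. Phys.}, 16:310--328, 1970.

\bibitem{Gi} J.~Ginster.
Plasticity as the $\Gamma$-limit of a two-dimensional dislocation energy: the critical
regime without the assumption of well-separateness. arXiv:1805.12195.

\bibitem{GT} A.~Giuliani and F.~Theil.
Long range order in atomistic models for solids.
{\em J. Eur. Math. Soc.}, 24:3505--3555, 2022.

\bibitem{HMR} M.~Heydenreich, F.~Merkl, and S.~W.~W. Rolles.
Spontaneous breaking of rotational symmetry in the presence of defects.
{\em Electron. J. Probab.}, 19, 2014.

\bibitem{ISV} D.~Ioffe, S.~Shlosman, and Y.~Velenik.
2D models of statistical physics with continuous symmetry: the case of singular
interactions. {\em Comm. Math. Phys.}, 226:433--454, 2002.

\bibitem{JK} W.~Janke and H.~Kleinert.
From first-order to two continuous melting transitions: Monte Carlo study of a new 2D
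lattice-defect model. {\em Phys. Rev. Lett.}, 61:2344, 1988.

\bibitem{Kl} H.~Kleinert.
Lattice defect model with two successive melting transitions.
{\em Phys. Lett. A}, 130:443, 1988.

\bibitem{KT} J.~M. Kosterlitz and D.~J. Thouless.
Ordering, metastability and phase transitions in two-dimensional systems.
{\em J. Phys. C}, 6:1181--1203, 1973.

\bibitem{LL} G.~Lauteri and S.~Luckhaus.
An energy estimate for dislocation configurations and the emergence of Cosserat-type
structures in metal plasticity. arXiv:1608.06155.

\bibitem{M} N.~D. Mermin. Crystalline order in two dimensions.
{\em Phys. Rev.}, 176:250--254, 1968.

\bibitem{NPW} P.~Neff, D.~Pauly, and K.-J. Witsch.
A canonical extension of Korn's first inequality to H(Curl) motivated by gradient
plasticity with plastic spin.
{\em C. R. Math. Acad. Sci. Paris}, 349:1251--1254, 2011.

\bibitem{NH} D.~R. Nelson and B.~I. Halperin.
Dislocation-mediated melting in two dimensions.
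{\em Phys. Rev. B}, 19:2457--2484, 1979.

\bibitem{RS} O.~Regev and N.~Stephens-Davidowitz.
An inequality for Gaussians on lattices.
{\em SIAM J. Discrete Math.}, 31:749--757, 2017.

\bibitem{Ru} W.~Rudin. {\em Fourier Analysis on Groups}. Interscience, New York, 1962.

\bibitem{Y} A.~P. Young. Melting and the vector Coulomb gas in two dimensions.
{\em Phys. Rev. B}, 19:1855--1866, 1979.

\end{thebibliography}}

\end{document}
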